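\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\eps{\epsilon}

\begin{document}
\title{Point spectrum of rotational words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider discrete Schr\"odinger operators whose potential is the coding of an irrational rotation by two intervals. For every rotation number and every non-zero coupling, we construct an uncountable dense set of interval lengths for which the spectrum is pure point at a symmetric phase. If the rotation number has unbounded partial quotients, the eigenfunctions can be made to decay exponentially. This disproves a conjecture of Damanik, Liu and Qu. The examples are limits of critical parameters, at which the end-points of the intervals lie on one orbit.
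\end{abstract}
\maketitle

\section{Introduction}\label{section:Introduction}

A Schr\"odinger operator on the integers, with a potential taking finitely many values in an ordered but aperiodic way, is the simplest model of an electron in a quasicrystal. The spectra of such operators tend to be singular continuous; see \cite{Damanik} for a survey.

One of the oldest families of this kind acts on $\ell^2(\Z)$ by
\begin{equation}\label{eq:H}
\begin{split}
(H_V\psi)(n)&=\psi(n+1)+\psi(n-1)+V(n)\psi(n),\\
V(n)&=\lambda\,\chi_{[0,\beta)}(n\alpha+\theta \bmod 1).
\end{split}
\end{equation}
Here the rotation number $\alpha$ is irrational, the coupling $\lambda$ is real and non-zero, $0<\beta<1$, and $\theta$ is a phase. The sequence $V$ is called a \emph{rotational word}, or a circle map potential. The main results on the spectral type of (\ref{eq:H}) hold for every $\lambda$, and are as follows.
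\begin{enumerate}
\item[i)] There is never any absolutely continuous spectrum \cite{Kotani,LastSimon}.
\item[ii)] For all $\alpha$ and $\beta$, there are no eigenvalues for a residual set of phases \cite{HofKnillSimon}.
\item[iii)] If infinitely many partial quotients of $\alpha$ are at least 4, then for all $\beta$ there are no eigenvalues for almost every phase \cite{DelyonPetritis,Kaminaga}. The proofs exploit repetitions in $V$; for a recent study of the periodic structure of these words, see \cite{HetzelPavlov}.
\item[iv)] There are no eigenvalues for any phase if $\beta\equiv\alpha \pmod 1$ \cite{DamanikKillipLenz} and, more generally, if $\beta\in\Z\alpha+\Z$ \cite{DamanikLenzIV}.
\end{enumerate}

It is natural to ask whether iv) extends to all $\beta$, that is, whether (\ref{eq:H}) is always purely singular continuous. To our knowledge, no eigenvalue has been found for any choice of parameters. Rotational words are \emph{pattern Sturmian}, meaning that their maximal pattern complexity is $2n$ \cite{KamaeZamboni}. Damanik, Liu and Qu \cite{DamanikLiuQu} conjectured that every pattern Sturmian potential gives a spectrum of zero measure and purely singular continuous spectral measures, and they proved this for those of Toeplitz type.

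We show that the answer is negative, for every $\alpha$ and every $\lambda$. For uncountably many $\beta$ in any interval, the operator (\ref{eq:H}) with $\theta=\beta/2$ has a \emph{complete set of eigenvectors}. If $\alpha$ has unbounded partial quotients, then all of them can be made to decay exponentially.

The approach comes from the work of Roberts, Saito and Vivaldi \cite{RobertsSaitoVivaldi} on a piecewise linear map of the plane, which builds on \cite{LagariasRains}. They organise parameter space around \emph{critical curves}, on which the two boundary points of a partition belong to one orbit. On such a curve the letters at the boundary points are ambiguous, and altering them produces \emph{improper} words. Moreover, reversibility makes the word between these points a palindrome, whose continuant splits into two factors. For rotations the critical curves are the lines of item iv), on which no operator of the family has an eigenvalue. We shall find that the improper words on these lines behave in the opposite way, and that this behaviour can be handed from one line to another.

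The paper is arranged as follows. Section \ref{section:Background} collects facts on rotations and Green's functions. In section \ref{section:CriticalLines} we define the improper words, and use their palindromic structure to prove that they have pure point spectrum, with all eigenvalues in spectral gaps (theorem \ref{thm:Critical}). In section \ref{section:Neighbours} we select a sequence of nearby critical lines to which each of these eigenvalues persists (theorem \ref{thm:Persistence}). In section \ref{section:Localisation} we iterate this step, and obtain genuine rotational words with pure point spectrum (theorem \ref{thm:Main}). As a consequence, we determine the rotation numbers for which the Lyapunov exponent vanishes on the spectrum for all $\beta$ (corollary \ref{cor:Lyapunov}).

An estimate for a $4\times4$ matrix is deferred to an appendix.

\section{Background}\label{section:Background}

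The numbers $\alpha$ and $\lambda$ are fixed throughout.

\subsection{Rotations}

Let $x_n$ be the representative of $n\alpha$ modulo 1 in $(-1/2,1/2)$, so that $x_{-n}=-x_n$. Let $a_k$ be the partial quotients of $\alpha$, let $q_k$ be the denominators of its convergents, and put $\eps_k=|x_{q_k}|$. We shall only use large indices $k$. The signs of the $x_{q_k}$ alternate, $\eps_k$ decreases to zero, and
\begin{gather}
q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad \eps_{k-1}=a_{k+1}\eps_k+\eps_{k+1},\label{eq:CF}\\
|x_n|\geqslant\eps_k\qquad\mbox{for}\quad 0<|n|<q_{k+1}.\label{eq:Best}
\end{gather}

We fix an infinite set $\cK$ of indices, in one of two ways.
\begin{enumerate}
\item[(A)] Suppose that $a_k\geqslant2$ infinitely often. Then $q_{k+1}\geqslant\frac73q_k$ infinitely often. This is clear if $a_k\geqslant3$ infinitely often, and otherwise it follows from (\ref{eq:CF}), because eventually $q_{k-1}\geqslant q_k/3$. We let $\cK$ consist of such indices. If the $a_k$ are unbounded, we also require that $q_{k+1}/q_k\to\infty$ along $\cK$.
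\item[(B)] Suppose that $a_k=1$ for all large $k$. Then $\cK$ consists of all large indices, and $q_{k+1}/q_k\to(1+\sqrt5)/2$.
\end{enumerate}

The close returns
\begin{equation}\label{eq:M}
M_k=\{m\in\Z\,:\,0<|x_m|<\eps_k\}
\end{equation}
fall into small groups, which we call \textbf{clusters}.

\begin{lemma}\label{lma:Clusters}
Let $k\in\cK$ be large, and write $q=q_k$, $Q=q_{k+1}$. Then $|m|\geqslant Q$ for all $m\in M_k$, and the following holds.
\begin{enumerate}
\item[i)] In case {\rm(A)}, $M_k$ is a disjoint union of clusters $\{m,m+q\}$, at distance at least $Q-q$ from one another.
\item[ii)] In case {\rm(B)}, $M_k$ is a disjoint union of clusters of the forms $\{m,m+q\}$ and $\{m,m+q,m+Q,m+Q+q\}$, at distance at least $Q$ from one another.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is (\ref{eq:Best}). Let $M'$ be the set of $m\in M_k$ for which $x_m$ and $x_q$ have opposite signs. Then $M_k$ is the disjoint union of $M'$ and $M'+q$. If $n>0$ is the difference of two elements of $M'$, then $|x_n|<\eps_k$, so $n\geqslant Q$. This gives i).

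We cannot have $Q<n<Q+q$. Indeed, in that case $0<n-Q<q$ and $|x_{n-Q}|<\eps_k+\eps_{k+1}\leqslant\eps_{k-1}$, contrary to (\ref{eq:Best}). So consecutive elements of $M'$ differ either by $Q$ or by at least $Q+q$. In case (B) we have $2\eps_{k+1}>\eps_{k+1}+\eps_{k+2}=\eps_k$, so the difference $Q$ cannot occur twice in succession. This gives ii).
\end{proof}

\subsection{Spectra}

We write $\beta=2b$, with $0<b<1/2$. Let $\Omega_b$ be the closure, under pointwise convergence, of the set of potentials (\ref{eq:H}) as $\theta$ varies. This is a minimal and uniquely ergodic subshift, and it contains the two words
$$
n\mapsto\lambda\chi_{[-b,b)}(x_n),\qquad n\mapsto\lambda\chi_{(-b,b]}(x_n).
$$
The first of them corresponds to $\theta=\beta/2$. By minimality, all $H_W$ with $W\in\Omega_b$ have the same spectrum $\Sigma_b$.

By a \textbf{solution} for a potential $V$ and an energy $E\in\R$ we mean any real sequence with $H_Vu=Eu$. We put $\vec u(n)=(u(n),u(n+1))$. The transfer matrices send $\vec u(i)$ to $\vec u(j)$, and have unit determinant. Their Lyapunov exponent over $\Omega_b$ is denoted by $\gamma_b(E)$. A non-zero solution $u$ is \textbf{subordinate} if
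$$
\sum_{n=1}^Lu(n)^2\Big/\sum_{n=1}^Lv(n)^2\longrightarrow0\qquad (L\to\infty)
$$
for every solution $v$ independent of $u$. We shall rely on three known results.

\begin{proposition}\label{prop:Known}
\leavevmode
\begin{enumerate}
\item[i)] {\rm\cite{Johnson,Yoccoz}} We have $E\notin\Sigma_b$ if and only if, for some $c>0$, the transfer matrix over every factor of $\Omega_b$ of length $n$ has norm at least $c\,e^{cn}$. In that case there is a continuous invariant splitting over $\Omega_b$ into a uniformly contracted and a uniformly expanded line.
\item[ii)] {\rm\cite{DamanikLenzIV}} If $2b\in\Z\alpha+\Z$, then $\Sigma_b$ has zero Lebesgue measure, and no $H_W$ with $W\in\Omega_b$ has an eigenvalue.
\item[iii)] {\rm\cite{KhanPearson,JitomirskayaLast}} The singular part of the spectral measure of a bounded half-line Jacobi matrix is carried by the energies at which the solution satisfying the boundary condition is subordinate.
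\end{enumerate}
\end{proposition}

Part ii) is proved in \cite{DamanikLenzIV} for all quasi-Sturmian subshifts, namely the minimal ones whose factor complexity is eventually $n+\mathrm{const}$. For $2b\in\Z\alpha+\Z$, the subshift $\Omega_b$ is of this type \cite[theorem 10]{AlessandriBerthe}.

\begin{lemma}\label{lma:Green}
Let $W\in\Omega_b$ and $E\notin\Sigma_b$. Put $\gamma=\gamma_b(E)>0$ and $G=(H_W-E)^{-1}$. The following estimates are uniform in $i$ and $j$, as $|i-j|\to\infty$.
\begin{enumerate}
\item[i)] $|G(i,j)|\leqslant e^{-\gamma|i-j|+o(|i-j|)}$.
\item[ii)] If $|G(i,i)|$ and $|G(j,j)|$ exceed a fixed positive constant, then $|G(i,j)|=e^{-\gamma|i-j|+o(|i-j|)}$.
\end{enumerate}
Moreover, a non-zero solution $u$ that is square summable at $+\infty$ satisfies $|\vec u(n)|=e^{-\gamma n+o(n)}$ as $n\to+\infty$.
\end{lemma}

\begin{proof}
Let $u_+$ and $u_-$ be solutions spanning the contracted and the expanded line, respectively. The logarithm of the one-step stretching along each line is a continuous function on $\Omega_b$, with mean $\mp\gamma$. Unique ergodicity gives
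$$
\log\bigl(|\vec u_\pm(j)|/|\vec u_\pm(i)|\bigr)=\mp\gamma(j-i)+o(j-i),\qquad i<j,
$$
uniformly, and the last assertion follows. The angle between the two lines is bounded away from zero, so the Wronskian $\omega$ of $u_\pm$ has modulus comparable to $|\vec u_-(i)||\vec u_+(i)|$. Put $\xi_\pm(n)=|u_\pm(n)|/|\vec u_\pm(n)|\leqslant1$. For $i\leqslant j$ we have
$$
|G(i,j)|=\frac{|u_-(i)u_+(j)|}{|\omega|}\asymp\xi_-(i)\,\xi_+(j)\,\frac{|\vec u_+(j)|}{|\vec u_+(i)|},
$$
which gives i). The case $i=j$ shows that a lower bound on $|G(i,i)|$ bounds both $\xi_\pm(i)$ from below, and this gives ii).
\end{proof}

\section{Critical lines}\label{section:CriticalLines}

We say that $b\in(0,1/2)$ is \textbf{critical} if $b=x_N$ for some integer $N$. The orbit $(x_n)$ then meets both end-points of $[-b,b]$, at times $\pm N$. Critical values are dense, and the corresponding points $(\alpha,\beta)$ lie on the lines $\beta\equiv2N\alpha\pmod 1$.

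Each of the two words of $\Omega_b$ displayed above assigns different letters to the times $N$ and $-N$. Assigning the same letter to both, we obtain the \textbf{improper words}
$$
V_b^{+}(n)=\lambda\chi_{[-b,b]}(x_n),\qquad V_b^{-}(n)=\lambda\chi_{(-b,b)}(x_n),
$$
which are even functions of $n$. In this section and the next we fix a critical value $b=x_N$ and a sign $s=\pm1$, and we write
\begin{equation}\label{eq:W}
h=|N|,\qquad \mu=s\lambda,\qquad V=V_b^s,\qquad W=V-\mu\delta_N.
\end{equation}
Both $W$ and its reflection $V-\mu\delta_{-N}$ belong to $\Omega_b$. The index $k$ will always be so large that $\eps_k<\min(b,1/2-b)$ and $q_k>4h$.

Near a close return of the orbit, one sees a copy of $W$ or of its reflection. For $m\neq0$, put $\nu(m)=N$ if $sx_m>0$, and $\nu(m)=-N$ otherwise.

\begin{lemma}\label{lma:Copy}
Let $0<|x_m|\leqslant\eps_k$. If $|j|<q_{k+1}-h$ and $m+j\neq\pm N$, then
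$$
V(m+j)=W(m+j)=V(j)-\mu\delta_{\nu(m)}(j).
$$
\end{lemma}

\begin{proof}
The first equality holds because $m+j\neq N$. For $j=\pm N$ we have $x_{m+j}=\pm b+x_m$. Exactly one of these two points lies in $(-b,b)$, the choice being determined by the sign of $x_m$, and the second equality follows by inspection. For the other values of $j$, (\ref{eq:Best}) shows that $x_j$ lies at distance at least $\eps_k$ from $\pm b$ on the circle. The point $x_{m+j}$ is within $\eps_k$ of $x_j$, and differs from $\pm b$. So the short arc joining $x_j$ to $x_{m+j}$ avoids $\pm b$, and the two letters agree.
\end{proof}

\subsection{Palindromes and transfer maps}

Fix an energy $E$, and let $\cS$ be the two-dimensional space of solutions for $V$. The reflection $(Rf)(n)=f(-n)$ acts on $\cS$. Let $\varphi_e$ be the even solution with $\varphi_e(0)=1$, and $\varphi_o$ the odd solution with $\varphi_o(1)=1$. Their Wronskian is 1.

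The values $\varphi_e(N)$ and $\varphi_o(N)$ are non-zero polynomials in $E$. Up to constants, they are the two factors of the continuant of the palindrome lying between the times $-h$ and $h$, as in \cite[section 3.1]{RobertsSaitoVivaldi}.

By lemma \ref{lma:Copy}, $V(q_k+j)=V(j)$ for $h-q_k<j<-h$. Hence there is a linear map $T_k:\cS\to\cS$, of unit determinant, such that
\begin{equation}\label{eq:T}
(T_kf)(j)=f(q_k+j),\qquad h-q_k\leqslant j\leqslant-h.
\end{equation}
It follows that $(RT_kf)(j)=f(q_k-j)$ for $h\leqslant j\leqslant q_k-h$. So $RT_k$ is an involution and, with the notation
$$
\cN_L(f)=\Bigl(\sum_{n=h}^Lf(n)^2\Bigr)^{1/2},
$$
it satisfies
\begin{equation}\label{eq:Isometry}
\cN_{q_k-h}(RT_kf)=\cN_{q_k-h}(f).
\end{equation}

Next we describe the passage through a close return. For $\nu=\pm N$, let $d_\nu\in\cS$ be given by $d_\nu(\nu)=0$, $d_\nu(\nu+1)=1$, and define
$$
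U_\nu g=g+\mu\,g(\nu)\,d_\nu,\qquad g\in\cS.
$$
The sequence equal to $g$ for $j\leqslant\nu$ and to $U_\nu g$ for $j\geqslant\nu$ is a solution for the potential $V-\mu\delta_\nu$. Now let $m>2h$ and $|x_m|\leqslant\eps_k$, and suppose that $f,g\in\cS$ satisfy $f(m+j)=g(j)$ for $j=-h-1,-h$. Then lemma \ref{lma:Copy} gives
\begin{equation}\label{eq:Passage}
f(m+j)=
\begin{cases}
g(j)&-h\leqslant j\leqslant\nu(m)\\
(U_{\nu(m)}g)(j)&\nu(m)\leqslant j\leqslant q_{k+1}-h.
\end{cases}
\end{equation}

\begin{proposition}\label{prop:Subordinate}
Let $u$ be one of $\varphi_e,\varphi_o$. If $u$ is subordinate and $u(N)\neq0$, then $E\notin\Sigma_b$.
\end{proposition}

\begin{proof}
Let $v$ be the other one of $\varphi_e,\varphi_o$, and use $(u,v)$ as a basis of $\cS$. By hypothesis, $\eta(L)=\cN_L(u)/\cN_L(v)$ tends to zero. The Wronskian of $u$ and $d_\nu$ is $u(\nu)$, so the $v$-coordinate of $d_\nu$ is $\pm u(\nu)$. Therefore the $v$-coordinate of $U_\nu u$ has modulus
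$$
\tau=|\lambda|\,u(N)^2>0,\qquad \nu=\pm N.
$$
The involution $RT_k$ has determinant $-1$, hence zero trace. So we may write
$$
T_ku=A_ku+C_kv,\qquad T_kv=B_ku+A_kv,\qquad A_k^2-B_kC_k=1.
$$
Put $\eta_k=\eta(q_k-h)$. Applying (\ref{eq:Isometry}) to $u$ and to $v$, and using the triangle inequality, we find
\begin{equation}\label{eq:ABC}
|C_k|\leqslant\eta_k(1+|A_k|),\qquad |A_k|\leqslant1+\eta_k|B_k|.
\end{equation}

First we show that $|B_k|\to\infty$. Suppose that $B_k$ is bounded along a subsequence, to which we restrict ourselves. By (\ref{eq:ABC}), $T_k$ is bounded and $C_k\to0$, whence $|A_k|\to1$. Let $U=U_{\nu(q_k)}$. Then $UT_ku$ is bounded, and the modulus of its $v$-coordinate tends to $\tau$. Put $L'=q_{k+1}-h$ and $L=q_k+L'$. From (\ref{eq:Passage}) with $m=q_k$ we obtain
\begin{align*}
\cN_L(u)&\geqslant\cN_{L'}(UT_ku)\geqslant(\tau-o(1))\,\cN_{L'}(v),\\
\cN_L(v)^2&\leqslant\cN_{q_k-h}(v)^2+O(1)+\cN_{L'}(UT_kv)^2=O\bigl(\cN_{L'}(v)^2\bigr).
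\end{align*}
Here the term $O(1)$ accounts for the sites within distance $h$ of $q_k$. These inequalities contradict $\eta(L)\to0$.

Thus $|B_k|\to\infty$, and (\ref{eq:ABC}) shows that $T_k/B_k$ converges to the map $xu+yv\mapsto yu$. Choose $c$ so large that the cone
$$
\{xu+yv\,:\,|x|\leqslant c|y|\}
$$
contains both vectors $U_{\pm N}u$ in its interior. For $k$ large, the four maps
\begin{equation}\label{eq:Four}
U_{\pm N}T_k,\qquad U_{\pm N}T_{k+1}
\end{equation}
send this cone into itself, and multiply $|y|$ by at least 2 there. Fix such a $k$.

Define $m_1=q_k$, and let $m_{i+1}$ be obtained from $m_i$ by adding that element $q$ of $\{q_k,q_{k+1}\}$ for which $x_q$ and $x_{m_i}$ have opposite signs. By induction, $|x_{m_i}|\leqslant\eps_k$ for all $i$. Identify $\cS$ with $\R^2$ by $f\mapsto\vec f(h)$. By (\ref{eq:T}) and (\ref{eq:Passage}), the transfer matrix of $V$ from $m_i+h$ to $m_{i+1}+h$ is then one of the maps (\ref{eq:Four}). The gaps $m_{i+1}-m_i$ are bounded, so the transfer matrices of $V$ to the right of $m_1+h$ grow exponentially with their length, uniformly in the starting point. By minimality, every factor of $\Omega_b$ occurs there. Proposition \ref{prop:Known} i) now gives $E\notin\Sigma_b$.
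\end{proof}

\subsection{The spectrum of an improper word}

\begin{theorem}\label{thm:Critical}
Let $b$ be critical, and let $V=V_b^\pm$. Then $H_V$ has an orthonormal basis of eigenvectors, and none of its eigenvalues belongs to $\Sigma_b$.
\end{theorem}

\begin{proof}
The operator $H_V$ is a rank one perturbation of $H_W$, so its spectrum outside $\Sigma_b$ consists of isolated eigenvalues. We must show that its spectral projection on $\Sigma_b$ vanishes.

The restrictions of $H_V$ to even and to odd vectors are half-line Jacobi matrices. The solutions satisfying their boundary conditions are $u=\varphi_e$ and $u=\varphi_o$, respectively. Consider the spectral measure of either matrix, restricted to $\Sigma_b$. It is singular, by proposition \ref{prop:Known} ii). By propositions \ref{prop:Known} iii) and \ref{prop:Subordinate}, it is carried by the finitely many energies at which $u(N)=0$. An atom at one of them would give an eigenvector of $H_V$ vanishing at $N$. This would also be an eigenvector of $H_W$, and there are none.
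\end{proof}

In particular, the improper words do not belong to $\Omega_b$, so theorem \ref{thm:Critical} does not yet concern the family (\ref{eq:H}). However, $V_b^+$ and $V_b^-$ are the limits of rotational words as the half-length tends to $b$ from above and from below, respectively. We exploit this next.

\section{Neighbouring critical lines}\label{section:Neighbours}

We keep the notation (\ref{eq:W}). For $k\in\cK$, we write $q=q_k$ and $Q=q_{k+1}$, and we define the $k$-th \textbf{neighbour} of $(b,s)$ by
\begin{equation}\label{eq:Neighbour}
b'=b+s\eps_k,\qquad s'=-s,\qquad V'=V_{b'}^{s'}.
\end{equation}
The value $b'$ is again critical, since it equals one of $x_{N\pm q}$. The words $V$ and $V'$ differ precisely at the times $n$ for which $|x_n|$ lies strictly between $b$ and $b'$. In terms of (\ref{eq:M}),
\begin{equation}\label{eq:S}
V'=V+\mu\chi_S,\qquad S=\{m+\nu(m)\,:\,m\in M_k\}.
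\end{equation}
The set $S$ inherits the clusters of $M_k$, with distances altered by at most $2h$. Every $n\in S$ satisfies $|n|\geqslant Q-h$.

Thus $V'$ contains infinitely many copies of the defect that distinguishes $V$ from $W$, and these could resonate with the original one. The purpose of the choice (\ref{eq:Neighbour}) is that every copy has a partner at distance about $q$, while the original has none. The interaction between partners moves their energies away from that of the original. An unpaired site in a dimerised chain binds a state for a similar reason \cite{SuSchriefferHeeger}.

Let $\psi$ be a real unit eigenvector of $H_V$, with eigenvalue $E$. By theorem \ref{thm:Critical} we may define $G=(H_W-E)^{-1}$, and $\gamma=\gamma_b(E)$ is positive. The eigenvalue equation reads $\psi=-\mu\psi(N)G(\cdot,N)$. Hence
\begin{equation}\label{eq:Psi}
\psi(N)\neq0,\qquad G(N,N)=-1/\mu,\qquad |\psi(n)|\leqslant e^{-\gamma|n|+o(|n|)}.
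\end{equation}

We first study the potential in which the original defect has been removed,
$$
Y=W+\mu\chi_S=V'-\mu\delta_N.
$$
Put
$$
(\kappa,\Lambda)=
\begin{cases}
(q,\;Q-q)&\mbox{in case (A)}\\
(3q-Q,\;Q)&\mbox{in case (B)}.
\end{cases}
$$
The ratio $\kappa/\Lambda$ is at most $3/4$ in case (A), and tends to $0.854\ldots$ in case (B). So, for large $k$,
\begin{equation}\label{eq:Margin}
q\leqslant\kappa\leqslant0.9\,\Lambda,\qquad Q/2\leqslant\Lambda\leqslant Q.
\end{equation}

For $w\geqslant0$ we use the weighted norms
$$
\|X\|_w=\sup_i\sum_je^{w|i-j|}|X(i,j)|,\qquad |\phi|_w=\sup_ne^{w|n|}|\phi(n)|.
$$
The first is submultiplicative, and $|X\phi|_w\leqslant\|X\|_w|\phi|_w$. For symmetric $X$, the operator norm $\|X\|$ on $\ell^2$ is at most $\|X\|_0$. In the rest of this section, limits and the symbol $o(Q)$ refer to $k\to\infty$ in $\cK$, with $b$, $s$ and $\psi$ fixed.

\begin{lemma}\label{lma:Resolvent}
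For all large $k\in\cK$, the operator $H_Y-E$ is invertible, and the following holds.
\begin{enumerate}
\item[i)] $\|(H_Y-E)^{-1}\|\leqslant e^{\gamma\kappa+o(Q)}$.
\item[ii)] If $Q/q\to\infty$ and $0<w<\gamma$, then $\|(H_Y-E)^{-1}\|_w\leqslant e^{o(Q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P:\ell^2(\Z)\to\ell^2(S)$ be the restriction, and consider the Birman--Schwinger matrix $K=\mu^{-1}+PGP^*$. If $K$ is invertible, then so is $H_Y-E$, and
\begin{equation}\label{eq:BS}
(H_Y-E)^{-1}=G-GP^*K^{-1}PG.
\end{equation}

We begin with the diagonal of $K$. Let $n=m+\nu(m)\in S$. Since $|m|\geqslant Q$, lemma \ref{lma:Copy} shows that the potentials $W(m+\cdot)$ and $V-\mu\delta_{\nu(m)}$ agree for $|j|<Q-h$. The latter potential is $W$ or its reflection. In either case, its Green's function at $(\nu(m),\nu(m))$ equals $G(N,N)=-1/\mu$. The second resolvent identity expresses the difference of the two Green's functions at this point as a sum over $|j|\geqslant Q-h$. Each term is bounded by $|\lambda|$ times a product of two Green's functions, to which lemma \ref{lma:Green} i) applies. Therefore
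\begin{equation}\label{eq:Diagonal}
|K(n,n)|=|G(n,n)+1/\mu|\leqslant e^{-2\gamma Q+o(Q)},
\end{equation}
uniformly for $n\in S$. In particular $|G(n,n)|>1/(2|\lambda|)$ on $S$ for large $k$, and lemma \ref{lma:Green} ii) gives
\begin{equation}\label{eq:OffDiagonal}
|K(n,n')|=e^{-\gamma|n-n'|+o(|n-n'|)},\qquad n\neq n'\in S.
\end{equation}

Write $K=K_0+K_1$, where $K_0$ retains the off-diagonal entries that join two sites of the same cluster. Distinct clusters are at least $\Lambda-2h$ apart, by lemma \ref{lma:Clusters}. So (\ref{eq:Diagonal}) and (\ref{eq:OffDiagonal}) give
\begin{equation}\label{eq:K1}
\|K_1\|_w\leqslant e^{-(\gamma-w)\Lambda+o(Q)},\qquad 0\leqslant w<\gamma.
\end{equation}
The matrix $K_0$ is block diagonal. The block of a cluster of two sites is
$$
\begin{pmatrix}0&g\\g&0\end{pmatrix},\qquad |g|=e^{-\gamma q+o(q)}.
$$
Clusters of four sites occur only in case (B). By lemma \ref{lma:Four} in the appendix, the inverse of such a block has entries bounded by $e^{\gamma(3q-Q)+o(Q)}$. In both cases, then,
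$$
\|K_0^{-1}\|_0\leqslant e^{\gamma\kappa+o(Q)}.
$$
By (\ref{eq:Margin}) and (\ref{eq:K1}), $\|K_0^{-1}\|_0\|K_1\|_0\to0$. The Neumann series shows that $K$ is invertible, with $\|K^{-1}\|\leqslant2\|K_0^{-1}\|_0$, and i) follows from (\ref{eq:BS}).

Under the hypothesis of ii) we are in case (A), and
$$
\|K_0^{-1}\|_w\leqslant e^{(\gamma+w)q+o(q)}=e^{o(Q)}.
$$
By (\ref{eq:K1}), the Neumann series now converges in the norm $\|\cdot\|_w$ as well. Since $\|G\|_w$ is finite and independent of $k$, ii) follows from (\ref{eq:BS}).
\end{proof}

\begin{theorem}\label{thm:Persistence}
For all large $k\in\cK$, the operator $H_{V'}$ of the neighbour {\rm(\ref{eq:Neighbour})} has an eigenvalue $E'$ and a real unit eigenvector $\psi'$ with the following properties.
\begin{enumerate}
\item[i)] $E'\to E$ and $\|\psi'-\psi\|\to0$.
\item[ii)] If $Q/q\to\infty$ and $0<w<\gamma$, then $|\psi'-\psi|_w\to0$, and $\gamma_{b'}(E')>w$ for all large $k$.
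\end{enumerate}
\end{theorem}

\begin{proof}
Let $r=\|(H_Y-E)^{-1}\|^{-1}$, and let $\Pi$ be the spectral projection of $H_{V'}$ on the interval $(E-r,E+r)$. The rank of $\Pi$ is at most one. Otherwise its range would contain a vector $\phi\neq0$ with $\phi(N)=0$, and then
$$
\|(H_Y-E)\phi\|=\|(H_{V'}-E)\phi\|<r\|\phi\|,
$$
which is impossible. On the other hand, (\ref{eq:S}) and (\ref{eq:Psi}) give
$$
\|(H_{V'}-E)\psi\|=\|\mu\chi_S\psi\|\leqslant e^{-\gamma Q+o(Q)}.
$$
By lemma \ref{lma:Resolvent} i) and (\ref{eq:Margin}), this quantity is $o(r)$. The spectral theorem gives $\|\psi-\Pi\psi\|\to0$. So $\Pi$ has rank one, and $\psi'=\Pi\psi/\|\Pi\psi\|$ is an eigenvector which tends to $\psi$. Its eigenvalue satisfies
\begin{equation}\label{eq:Shift}
|E'-E|\leqslant\frac{\|(H_{V'}-E)\psi\|}{\|\Pi\psi\|}\leqslant e^{-\gamma Q+o(Q)}.
\end{equation}
This establishes i).

Now assume the hypothesis of ii). By (\ref{eq:Shift}), lemma \ref{lma:Resolvent} ii) and a Neumann series, we have $\|(H_Y-E')^{-1}\|_w\leqslant e^{o(Q)}$. Put $t=\psi(N)/\psi'(N)$, which tends to 1 by i). Both $(H_Y-E')t\psi'$ and $(H_W-E)\psi$ are equal to $-\mu\psi(N)\delta_N$. Therefore
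$$
(H_Y-E')(t\psi'-\psi)=(E'-E)\psi-\mu\chi_S\psi.
$$
By (\ref{eq:Psi}) and (\ref{eq:Shift}), the norm $|\cdot|_w$ of the right-hand side is at most $e^{-(\gamma-w)Q+o(Q)}$. Hence $|t\psi'-\psi|_w\to0$, and so $|\psi'-\psi|_w\to0$.

Finally, apply this with some $w'\in(w,\gamma)$ in place of $w$. For large $k$ we find $|\psi'|_{w'}<\infty$. Far to the right, $V'$ agrees with a word of $\Omega_{b'}$, and $E'\notin\Sigma_{b'}$ by theorem \ref{thm:Critical}. The last assertion of lemma \ref{lma:Green} then gives $\gamma_{b'}(E')\geqslant w'>w$.
\end{proof}

\section{Localisation}\label{section:Localisation}

We pass from neighbour to neighbour, carrying along a growing finite family of eigenvectors.

\begin{theorem}\label{thm:Main}
Let $\alpha$ be irrational and $\lambda\neq0$. Every open subinterval of $(0,1)$ contains uncountably many $\beta$ for which the operator {\rm(\ref{eq:H})}, with $\theta=\beta/2$, has the following properties.
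\begin{enumerate}
\item[i)] It has pure point spectrum, and the orbit $n\alpha+\theta$ avoids both $0$ and $\beta$.
\item[ii)] If the partial quotients of $\alpha$ are unbounded, then all its eigenvectors decay exponentially, and the Lyapunov exponent is positive at all its eigenvalues.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a critical value $b_1$ with $2b_1$ in the given interval, and let $s_1=+1$. We construct a sequence $(b_j,s_j)$, each term being a neighbour of the previous one, with index $k_j$. We write $V_j=V_{b_j}^{s_j}$. At stage $j$ we also have orthonormal eigenvectors $\psi_{j,1},\ldots,\psi_{j,r_j}$ of $H_{V_j}$, with eigenvalues $E_{j,i}$. These eigenvalues are distinct, because constancy of the Wronskian makes all eigenvalues simple.

Suppose that $(b_j,s_j)$ is given, together with the eigenvectors inherited from the previous stage (there are none for $j=1$). By theorem \ref{thm:Critical} we can enlarge this finite family so that
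\begin{equation}\label{eq:Mass}
\sum_{i\leqslant r_j}\psi_{j,i}(n)^2>1-2^{-j},\qquad |n|\leqslant j.
\end{equation}
Next we apply theorem \ref{thm:Persistence} to each member of the family. For every sufficiently large $k_j\in\cK$, we obtain a neighbour $(b_{j+1},s_{j+1})$ and unit eigenvectors $\psi_{j+1,i}$ of $H_{V_{j+1}}$, $i\leqslant r_j$, such that
\begin{equation}\label{eq:Cauchy}
\sum_{i\leqslant r_j}\bigl(\|\psi_{j+1,i}-\psi_{j,i}\|+|E_{j+1,i}-E_{j,i}|\bigr)<2^{-j}.
\end{equation}
For large $k_j$ the new eigenvalues are distinct, so the new vectors are orthonormal. We also require that $k_j>k_{j-1}$, that $2b_2$ lie in the given interval, and that the set $S$ of (\ref{eq:S}) avoid $[-j,j]$.

The steps $b_{j+1}-b_j$ alternate in sign, and their moduli decrease to zero. Hence $b_j$ converges to a limit $b$, which lies strictly between $b_j$ and $b_{j+1}$ for every $j$. No $|x_n|$ with $|n|\leqslant j$ lies strictly between these two numbers, by our condition on $S$. So $|x_n|\neq b$ for all $n$. It follows that $V_j$ converges pointwise to
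$$
V_\infty(n)=\lambda\chi_{[-b,b)}(x_n),
$$
which is the potential (\ref{eq:H}) with $\beta=2b$ and $\theta=\beta/2$. The orbit $n\alpha+\theta$ avoids $0$ and $\beta$, and $\beta$ lies in the given interval.

By (\ref{eq:Cauchy}), the limits $\psi_i=\lim_j\psi_{j,i}$ exist in $\ell^2(\Z)$ and are orthonormal, and the limits $E_i=\lim_jE_{j,i}$ exist as well. Passing to the limit at each site, we get $H_{V_\infty}\psi_i=E_i\psi_i$. From (\ref{eq:Mass}) and (\ref{eq:Cauchy}) we obtain
$$
\Bigl(\sum_{i\leqslant r_j}\psi_i(n)^2\Bigr)^{1/2}\geqslant(1-2^{-j})^{1/2}-2^{1-j},\qquad |n|\leqslant j.
$$
Thus $\sum_i\psi_i(n)^2=1$ for every $n$. Every $\delta_n$ therefore lies in the closed span of the $\psi_i$, and i) holds.

Now let the partial quotients be unbounded, so that $q_{k+1}/q_k\to\infty$ along $\cK$. When the $i$-th eigenvector first enters the family, at stage $j$ say, we put $w_i=\gamma_{b_j}(E_{j,i})/2$. By (\ref{eq:Psi}), $|\psi_{j,i}|_{w_i}$ is finite. By theorem \ref{thm:Persistence} ii), at this stage and all later ones we may add the requirements
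$$
|\psi_{j+1,i}-\psi_{j,i}|_{w_i}<2^{-j},\qquad \gamma_{b_{j+1}}(E_{j+1,i})>w_i,\qquad i\leqslant r_j.
$$
The second of these allows the theorem to be applied again at the next stage. The first gives $|\psi_i|_{w_i}<\infty$, so every eigenvector decays exponentially.

The transfer matrices have unit determinant, so at the energy $E_i$ the one from $0$ to $n$ has norm at least $|\vec\psi_i(0)|/|\vec\psi_i(n)|$. Over a uniquely ergodic system, the growth rate of a continuous cocycle along any orbit is at most its Lyapunov exponent \cite{Furman}. Hence $\gamma_b(E_i)\geqslant w_i>0$, and ii) holds.

It remains to count the values of $b$. At each stage all large indices in $\cK$ are allowed. Select two of them, and make all later steps smaller than one third of the distance between the two resulting values of $b_{j+1}$. Since $|b-b_{j+1}|$ is smaller than the next step, distinct sequences of choices lead to distinct limits.
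\end{proof}

The potentials of theorem \ref{thm:Main} are uniformly recurrent and pattern Sturmian. So the assertion on spectral measures in the conjecture of \cite{DamanikLiuQu} is false. For the same $\alpha$, $\beta$ and $\lambda$, a residual set of phases gives purely singular continuous spectrum \cite{HofKnillSimon}. The spectral type thus depends on the phase.

The arithmetical hypothesis in part ii) cannot be weakened.

\begin{corollary}\label{cor:Lyapunov}
Let $\alpha$ be irrational and $\lambda\neq0$. The Lyapunov exponent of {\rm(\ref{eq:H})} vanishes on the spectrum for every $\beta\in(0,1)$ if and only if $\alpha$ has bounded partial quotients.
\end{corollary}

\begin{proof}
For bounded partial quotients, Damanik and Lenz showed that Boshernitzan's condition holds for every $\beta$ \cite{DamanikLenzZero}, and that it forces the exponent to vanish on the spectrum \cite{DamanikLenzB}. The converse is theorem \ref{thm:Main} ii).
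\end{proof}

Our values of $\beta$ depend on $\lambda$, and the construction uses the symmetric phase in an essential way. It does not decide whether eigenvalues can occur for a set of $\beta$, or of phases, of positive measure.

\section*{Appendix: clusters of four sites}

\begin{lemma}\label{lma:Four}
Let $\gamma>0$, and let $q,Q\to\infty$ with $Q/q\to(1+\sqrt5)/2$. Put $(y_1,y_2,y_3,y_4)=(0,q,Q,Q+q)$. Let $(g_{ij})$ be a symmetric $4\times4$ matrix with zero diagonal, such that
$$
|g_{ij}|=e^{-\gamma|y_i-y_j|+o(Q)},\qquad i\neq j.
$$
Then the matrix is eventually invertible, and the entries of its inverse are bounded by $e^{\gamma(3q-Q)+o(Q)}$.
\end{lemma}

\begin{proof}
The determinant is
$$
p_1^2+p_2^2+p_3^2-2(p_1p_2+p_1p_3+p_2p_3),
$$
where $p_1=g_{12}g_{34}$, $p_2=g_{13}g_{24}$ and $p_3=g_{14}g_{23}$. We have $|p_1|=e^{-2\gamma q+o(Q)}$, while $|p_2|$ and $|p_3|$ are $e^{-2\gamma Q+o(Q)}$. So the determinant is $e^{-4\gamma q+o(Q)}$.

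Each non-zero term of a $3\times3$ minor is a product of three off-diagonal entries, taken from distinct rows and distinct columns. We claim that the corresponding distances $|y_i-y_j|$ add up to at least $Q+q$. The entries $g_{23}$ and $g_{32}$ have distance $Q-q$, and all others have distance at least $q$. If at most one of these two entries occurs, the sum is at least $\min(3q,Q+q)=Q+q$. If both occur, the third entry is $g_{14}$ or $g_{41}$, which by itself has distance $Q+q$. Thus every minor is bounded by $e^{-\gamma(Q+q)+o(Q)}$, and Cramer's rule gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlessandriBerthe}
P. Alessandri and V. Berth\'e, Three distance theorems and combinatorics on words, \textit{Enseign. Math.} \textbf{44} (1998) 103--132.

\bibitem{Damanik}
D. Damanik, Strictly ergodic subshifts and associated operators, in \textit{Spectral Theory and Mathematical Physics}, Proc. Sympos. Pure Math. \textbf{76}, part 2, Amer. Math. Soc. (2007) 505--538.

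\bibitem{DamanikKillipLenz}
D. Damanik, R. Killip and D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, \textit{Comm. Math. Phys.} \textbf{212} (2000) 191--204.

\bibitem{DamanikLenzIV}
D. Damanik and D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, IV. Quasi-Sturmian potentials, \textit{J. Anal. Math.} \textbf{90} (2003) 115--139.

\bibitem{DamanikLenzB}
D. Damanik and D. Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, \textit{Duke Math. J.} \textbf{133} (2006) 95--123.

\bibitem{DamanikLenzZero}
D. Damanik and D. Lenz, Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials, \textit{J. Math. Pures Appl.} \textbf{85} (2006) 671--686.

\bibitem{DamanikLiuQu}
D. Damanik, Q.-H. Liu and Y.-H. Qu, Spectral properties of Schr\"odinger operators with pattern Sturmian potentials, preprint (2015), arXiv:1511.03834.

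\bibitem{DelyonPetritis}
F. Delyon and D. Petritis, Absence of localization in a class of Schr\"odinger operators with quasiperiodic potential, \textit{Comm. Math. Phys.} \textbf{103} (1986) 441--444.

\bibitem{Furman}
A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{33} (1997) 797--815.

\bibitem{HetzelPavlov}
L. Hetzel and R. Pavlov, Periodic structure and Schr\"odinger operators for codings of circle rotations, preprint (2026), arXiv:2609.00301.

\bibitem{HofKnillSimon}
A. Hof, O. Knill and B. Simon, Singular continuous spectrum for palindromic Schr\"odinger operators, \textit{Comm. Math. Phys.} \textbf{174} (1995) 149--159.

\bibitem{JitomirskayaLast}
S. Jitomirskaya and Y. Last, Power-law subordinacy and singular spectra, I. Half-line operators, \textit{Acta Math.} \textbf{183} (1999) 171--189.

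\bibitem{Johnson}
R. A. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, \textit{J. Differential Equations} \textbf{61} (1986) 54--78.

\bibitem{KamaeZamboni}
T. Kamae and L. Zamboni, Sequence entropy and the maximal pattern complexity of infinite words, \textit{Ergodic Theory Dynam. Systems} \textbf{22} (2002) 1191--1199.

\bibitem{Kaminaga}
M. Kaminaga, Absence of point spectrum for a class of discrete Schr\"odinger operators with quasiperiodic potential, \textit{Forum Math.} \textbf{8} (1996) 63--69.

\bibitem{KhanPearson}
S. Khan and D. B. Pearson, Subordinacy and spectral theory for infinite matrices, \textit{Helv. Phys. Acta} \textbf{65} (1992) 505--527.

\bibitem{Kotani}
S. Kotani, Jacobi matrices with random potentials taking finitely many values, \textit{Rev. Math. Phys.} \textbf{1} (1989) 129--133.

\bibitem{LagariasRains}
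J. C. Lagarias and E. Rains, Dynamics of a family of piecewise-linear area-preserving plane maps, II. Invariant circles, \textit{J. Difference Equ. Appl.} \textbf{11} (2005) 1137--1163.

\bibitem{LastSimon}
Y. Last and B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, \textit{Invent. Math.} \textbf{135} (1999) 329--367.

\bibitem{RobertsSaitoVivaldi}
J. A. G. Roberts, A. Saito and F. Vivaldi, Critical curves of a piecewise linear map (2021), arXiv:2104.07197.

\bibitem{SuSchriefferHeeger}
W. P. Su, J. R. Schrieffer and A. J. Heeger, Solitons in polyacetylene, \textit{Phys. Rev. Lett.} \textbf{42} (1979) 1698--1701.

\bibitem{Yoccoz}
J.-C. Yoccoz, Some questions and remarks about $\mathrm{SL}(2,\R)$ cocycles, in \textit{Modern Dynamical Systems and Applications}, Cambridge Univ. Press (2004) 447--458.

\end{thebibliography}

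\end{document}
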